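# Time Expansion Cannot Be Avoided: The Complexity of Flows over Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Minimum-cost and multicommodity flows over time can be computed in the time-expanded network, whose size is proportional to the time horizon $T$ and so exponential in the input length $L$. Both problems are known to be NP-hard. We determine their exact complexity.

Fractional two-commodity flow over time is EXPTIME-complete, even in one fixed acyclic graph with unit capacities. In general graphs, no deterministic RAM algorithm solves it in time $T^{1-\varepsilon}L^{O(1)}$, and this lower bound uses no unproved hypothesis. Minimum-cost flow over time is PSPACE-complete, even in one fixed series-parallel multigraph with four vertices. The mixed evacuation problem, which Kamiyama recently showed to be polynomial, becomes EXPTIME-complete if its division of arc capacities may vary over time.

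## 1. Introduction

Ford and Fulkerson [10] introduced flows over time (dynamic flows) together with a general method for computing them: make one copy of the network for each time step and solve a static problem. The central algorithmic question of the subject is when this exponential *time expansion* can be avoided.

### 1.1 Previous results

Time expansion can be avoided for maximum flows [10] and for transshipments (Hoppe and Tardos [14]). Kamiyama [17] recently avoided it for the *mixed evacuation problem*. There, two modes of transport share a network, and the capacity of each arc is divided between them once and for all.

For the two main remaining problems, the known bounds were far apart.

* **Multicommodity flow over time** is weakly NP-hard, already for two commodities (Hall, Hippler and Skutella [11]).
* **Minimum-cost flow over time** is weakly NP-hard, already in series-parallel graphs (Klinz and Woeginger [18]). Kamiyama [16] studied it in a fixed graph with a constant flow value.

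For both, time expansion gives an exponential-time algorithm, and Fleischer and Skutella [9] gave approximation schemes that relax the horizon. To my knowledge, membership in NP was unresolved for both problems, and no unconditional superpolynomial lower bound was known.

A very recent preprint [23] announces hardness of the minimum-cost problem in a fixed graph. I know only its title and part of its bibliography, which points to the class PP. I therefore claim no priority for fixed-graph hardness as such.

Finally, Bläsius, Feilhauer and Westenfelder [2] showed that maximum flow over time becomes NP-hard if one arc changes its capacity once. They noted that membership in NP was unclear.

### 1.2 New results

Throughout, $T$ is the horizon and $L$ is the binary input length. The three theorems hold both with and without storage at intermediate vertices.

**Theorem 1.** *Two-commodity flow over time is EXPTIME-complete, and its integral version is NEXPTIME-complete. Each is hard already in one fixed acyclic graph with unit capacities, where the input consists only of the transit times, the horizon and the two demands.*

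Since $\mathrm P\ne\mathrm{EXPTIME}$, the problem has no polynomial-time algorithm. It therefore has no equivalent linear program that can be constructed in polynomial time. The next theorem is quantitative: up to factors $T^{\varepsilon}L^{O(1)}$, every algorithm needs as much time as it takes to write down the time-expanded network.

**Theorem 2.** *For every $\varepsilon>0$, no deterministic RAM algorithm decides two-commodity flow over time in time $T^{1-\varepsilon}L^{O(1)}$, even in acyclic graphs with unit capacities.*

**Theorem 3.** *Minimum-cost flow over time is PSPACE-complete. It is hard already in one fixed multigraph $s\rightrightarrows x\rightrightarrows y\rightrightarrows t$ consisting of three bundles of parallel arcs.*

Three vertices give a polynomial problem, so four is optimal. Minimum-cost *maximum* flow and minimum-cost *quickest* flow are PSPACE-hard as well (Section 5.3).

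These theorems also limit how solutions can be represented. Unless $\mathrm{NP}=\mathrm{PSPACE}$, neither problem has polynomial-size, efficiently checkable encodings of its solutions, such as the temporally repeated flows of [10].

**Corollary 4.** *If the division of arc capacities between the two modes may depend on time, the mixed evacuation problem is EXPTIME-complete. This holds in a fixed graph with one source, one sink and unit capacities.*

**Corollary 5.** *Storage-free maximum flow over time with piecewise constant capacities is PSPACE-complete. This holds in acyclic graphs in which only one arc changes its capacity, and does so only once.*

### 1.3 Sources of ideas

The high complexity of periodically specified formulas is known from Orlin [22] and Marathe, Hunt, Rosenkrantz and Stearns [19]. Our variable and clause gadgets follow the pattern of Even, Itai and Shamir [6], and Itai [15] showed that static two-commodity flows express linear programs. Theorem 2 adapts the simulation of RAMs by cyclic circuits of Heath, Kolesnikov and Ostrovsky [13] and Heath [12]. Fearnley and Jurdziński [7] obtained PSPACE-hardness by packing several counters into one bounded integer. The PSPACE upper bound rests on the isolation theorem of Fenner, Gurjar and Thierauf [8].

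The obstacle specific to our problems is that an instance cannot prescribe anything at a particular time. Its data are constant, it specifies only total amounts, and flow may wait anywhere. Lemmas 6 and 12 overcome this obstacle.

## 2. The model

Write $[n]=\{0,\dots,n-1\}$. All intervals are intervals of integers. A network is a directed multigraph $G=(V,A)$ with nonnegative integer capacities $u_a$, transit times $\tau_a$ and, where relevant, costs $c_a$. All numbers are given in binary.

The *time-expanded network* $G^T$ has vertex set $V\times[T]$ and two kinds of arcs.

* For $a=(v,w)\in A$ and $0\le\theta<T-\tau_a$, there is an arc from $(v,\theta)$ to $(w,\theta+\tau_a)$ with capacity $u_a$ and cost $c_a$.
* There are *holdover* arcs from $(v,\theta)$ to $(v,\theta+1)$ with infinite capacity and cost $0$.

An *$s$–$t$ flow over time* is a static flow from $(s,0)$ to $(t,T-1)$ in $G^T$. It is *storage-free* if it uses holdover arcs only at $s$ and $t$. We study two decision problems.

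* **Two-commodity flow over time.** Are there an $s_1$–$t_1$ flow over time of value $d_1$ and an $s_2$–$t_2$ flow over time of value $d_2$ whose sum respects the capacities?
* **Minimum-cost flow over time.** Is there an $s$–$t$ flow over time of value $d$ whose cost is at most a given budget?

Flows are fractional unless stated otherwise. For integer data, the fractional problems are equivalent to their continuous-time versions, by averaging over unit intervals (see [9]).

All graphs that we construct are acyclic. Hence $G^T$ is acyclic, and every flow decomposes into paths. The *waiting time* of such a path is the number of holdover arcs it uses at vertices other than its source and sink.

## 3. Two commodities

### 3.1 From formulas to flows

A *shift formula* $\Phi$ of length $N$ has a finite set of *names*. Each name $x$ provides variables $x(\theta)$ for $\theta\in[N]$. The formula is a list of *clause families*. A family $C$ stands for the clauses
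$$\lambda_1(\theta+\delta_1)\vee\dots\vee\lambda_r(\theta+\delta_r)\qquad(\theta\in[n_C]),$$
where each $\lambda_j$ is a name or a negated name, $1\le n_C\le N$, and $0\le\delta_j\le N-n_C$. By reindexing, we may let $\theta$ range over any interval on which all indices lie in $[N]$.

The numbers $N,n_C,\delta_j$ are written in binary. Erasing them leaves the *shape* of $\Phi$.

A *fractional solution* gives each variable a real value between $0$ and $1$ so that the literals of every clause sum to at least $1$, where $\neg x$ has value $1-x$.

A *Horn* formula has at most one positive literal in each clause. It has a fractional solution if and only if it is satisfiable. Indeed, make exactly the variables of value $1$ true. If all negated variables of a clause have value $1$, then the clause must contain a positive literal of value $1$.

**Lemma 6.** *From a shift formula $\Phi$ of length $N$ one can construct in polynomial time a two-commodity instance with unit capacities and $T=N$. Its graph is acyclic and depends only on the shape of $\Phi$. With or without storage:*

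1. *the instance is feasible if and only if $\Phi$ has a fractional solution;*
2. *it has an integral solution if and only if $\Phi$ is satisfiable.*

*Moreover, no $s_i$–$t_i$ flow over time has value greater than $d_i$.*

*Proof.* Transit times are $0$ unless specified.

*Names.* Let $x$ have $m\ge1$ occurrences in the list of families, indexed by $i\in\mathbb Z/m$. For each $i$, create vertices $l_i,r_i$ and arcs $s_1\to l_i$ and $r_i\to t_1$. Add a *true route* $l_i\to r_i$ and a *false route* $l_i\to r_{i+1}$.

If occurrence $i$ is positive, subdivide the false route from $l_i$ by two new vertices $p,q$. If it is negative, subdivide the true route instead. Call $p\to q$ the *shared arc* of that occurrence.

*Families.* For a family $C$, create vertices $c,c'$ and arcs $s_2\to c$ and $c'\to t_2$. For its $j$th literal, with shared arc $p\to q$, add

* an arc $c\to p$ of transit time $\delta_j$, and
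* an arc $q\to c'$ of transit time $N-n_C-\delta_j$.

Let $k_0$ be the total number of occurrences. Set $T=N$, $d_1=k_0N$ and $d_2=\sum_Cn_C$.

The graph is acyclic. Each $s_1$–$t_1$ path follows a single route and has transit time $0$. Each $s_2$–$t_2$ path has the form $s_2,c,p,q,c',t_2$ for a single family $C$ and has transit time $N-n_C$.

*Saturation excludes waiting.* Consider a flow on paths that all have transit time $D<T$. Suppose they use only $k$ different first arcs and $k$ different last arcs of $G$, each of capacity $1$.

A path that leaves the source at time $\sigma$ and waits for time $\omega$ reaches the sink at time $\sigma+D+\omega\le T-1$. Thus departures lie in $[0,T-D)$, arrivals lie in $[D,T)$, and the value is at most $k(T-D)$.

If equality holds, every first arc carries one unit at every time in $[0,T-D)$, and every last arc delivers one unit at every time in $[D,T)$. The mean arrival time then exceeds the mean departure time by exactly $D$. Hence no flow waits.

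Apply this to commodity 1 with $(k,D)=(k_0,0)$, and to the part of commodity 2 through each family $C$ with $(k,D)=(1,N-n_C)$. This proves the last assertion of the lemma. It also shows that every feasible solution meets all these bounds with equality and has no waiting.

*From flows to assignments.* Fix a feasible solution, a name $x$ and a time $\theta$. Let $y_i$ be the amount of commodity 1 entering the true route from $l_i$ at time $\theta$. The false route then carries $1-y_i$. Conservation at $r_{i+1}$ gives $y_{i+1}+1-y_i=1$. So the $y_i$ have a common value, which we call $x(\theta)$.

On the shared arc of an occurrence of a literal $\lambda$, commodity 1 uses capacity $1-\lambda(\theta)$ at time $\theta$. Now let $C$ be a family and $\theta\in[n_C]$. One unit of commodity 2 leaves $c$ at time $\theta$. The part using the $j$th shared arc enters that arc at time $\theta+\delta_j$, so it is at most $\lambda_j(\theta+\delta_j)$. Therefore $\sum_j\lambda_j(\theta+\delta_j)\ge1$. If the flows are integral, the assignment is Boolean.

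*From assignments to flows.* Given a fractional solution, send $x(\theta)$ along each true route of $x$ and $1-x(\theta)$ along each false route at time $\theta$. For each $C$ and $\theta\in[n_C]$, split one unit into parts $z_j\le\lambda_j(\theta+\delta_j)$. Send $z_j$ through the $j$th shared arc, departing at time $\theta$. This solution is feasible and storage-free. It can be chosen integral if the assignment is Boolean. ∎

### 3.2 Proof of Theorem 1

For the upper bounds, solve the linear program on $G^T$, or guess and check an integral solution.

For hardness, fix an EXPTIME-complete language that is decidable in time $2^{O(n)}$. Such languages exist by padding. Represent a nonempty input string $\xi$ by the integer $k\ge2$ with binary expansion $1\xi$.

There are a fixed one-tape Turing machine $\mathcal M$ and a fixed integer $e\ge1$ such that $\mathcal M$, started on $1^k$, decides $\xi$ within $k^e$ steps. We may assume that it never moves left of its initial cell. We regard a halting configuration as repeating forever.

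Put $W=k^e+5$ and $N=W^2$. These numbers have $O(|\xi|)$ bits. Consider the $W\times W$ computation tableau, with the input starting in column $2$. Each entry is a tape symbol, together with the state if the head is there. Columns $0,1,W-2,W-1$ are always blank and never contain the head.

Let $z(iW+j)$ be the entry in row $i$ and column $j$. The local transition function $F$ of $\mathcal M$ satisfies
$$z(\theta+W)=F\bigl(z(\theta-1),z(\theta),z(\theta+1)\bigr)\qquad(1\le\theta<N-W).\tag{1}$$
This also holds at row boundaries, where all four entries are blank. The values $z(0),\dots,z(W)$ and (1) determine the tableau. These initial values are constant on each of the four intervals $[0,1]$, $\{2\}$, $[3,k+1]$ and $[k+2,W]$.

Take a name $X_\gamma$ for each possible entry $\gamma$, and the following Horn families.

1. Four families of unit clauses assert $X_{z(\theta)}(\theta)$ for $0\le\theta\le W$.
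2. For every triple $(\alpha,\beta,\gamma)$ of entries, one family asserts
$$X_\alpha(\theta-1)\wedge X_\beta(\theta)\wedge X_\gamma(\theta+1)\Rightarrow X_{F(\alpha,\beta,\gamma)}(\theta+W)\qquad(1\le\theta<N-W).$$
3. For every $\gamma$ containing the rejecting state, one family asserts $\neg X_\gamma(\theta)$ for $\theta\in[N]$.

By induction, the first two groups force $X_{z(\theta)}(\theta)$ for every $\theta$. Making only these variables true satisfies both groups. So the formula is satisfiable if and only if $\mathcal M$ accepts. Its shape does not depend on $\xi$, and Lemma 6 gives EXPTIME-hardness in a fixed graph.

For the integral problem, start from an NEXPTIME-complete language and a nondeterministic machine with two choices per step, all of whose runs halt within $k^e$ steps. Add a name $g$, and let a head at tableau position $\theta$ make choice $g(\theta)$.

Now $F$ also depends on $g(\theta-1),g(\theta),g(\theta+1)$. In group 2, use one family for each setting of these three bits, with the corresponding literals added to the premise. Each assignment to $g$ determines a run, and every run arises in this way. The formula is therefore satisfiable if and only if some run accepts. Apply Lemma 6(2). ∎

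### 3.3 Proof of Corollary 4

In the mixed evacuation problem [17], each mode $i\in\{1,2\}$ has its own transit times, and the supply may be split freely between the modes. Mode $i$ may send $q_iw_i(a)$ units into arc $a$ per time step, where $w_1(a)+w_2(a)\le u_a$.

If $w_i(a)$ may depend on time, the problem is a linear program of exponential size, so it lies in EXPTIME. For $q_1=q_2=1$, its capacity constraint is the usual joint constraint on two flows.

Take a hard instance from Theorem 1. Give mode $i$ the original transit times, except that arcs incident to $s_{3-i}$ or $t_{3-i}$ get transit time $T$ and so cannot be used. Merge the sources into one source with supply $d_1+d_2$. Merge the sinks into one sink that can accept this amount. The time limit, in the convention of [17], is $T-1$.

A flow of mode $i$ is an $s_i$–$t_i$ flow of the original instance, and by Lemma 6 it has value at most $d_i$. Hence the whole supply can be evacuated exactly when the two-commodity instance is feasible. ∎

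## 4. An unconditional near-linear lower bound

By a RAM we mean a deterministic unit-cost word RAM with the usual instructions. Its word length may be any polynomial in the input length. We use the following form of the time hierarchy theorem (compare Cook and Reckhow [5]).

> Some language $\Lambda$ is decided by a RAM in $2^nn^{O(1)}$ steps, but by no RAM in $O(2^{(1-\eta)n})$ steps for any $\eta>0$.

The proof is the usual diagonalization. Read the input $\xi$ as a padded description of a program and its word-length polynomial. Simulate that program on $\xi$, keeping its memory in a trie, and stop after $2^n$ steps of the simulator. Accept if and only if the program has rejected. The simulator needs only $O(n)$-bit words, and its overhead for each fixed program is polynomial in $n$.

**Proposition 7.** *From a string $\xi$ of length $n$ one can construct, in time $n^{O(1)}$, a Horn shift formula of length $2^nn^{O(1)}$ that is satisfiable if and only if $\xi\in\Lambda$.*

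This implies Theorem 2. Lemma 6 turns the formula into an instance with $T=2^nn^{O(1)}$ and $L=n^{O(1)}$. An algorithm with running time $T^{1-\varepsilon}L^{O(1)}$, where we may assume $\varepsilon<1$, would decide $\Lambda$ in $O(2^{(1-\varepsilon/2)n})$ steps.

A computation tableau is too large for Proposition 7. Following [12, 13], we instead read each memory cell only once and route the reads through a permutation network. We must check that all of this can be expressed by polynomially many clause families.

### 4.1 Reading each cell once

**Lemma 8.** *From $\xi$ one can construct in polynomial time a number $M=2^m=2H$ with $m=n+O(\log n)$, a Boolean circuit $\Gamma$ and a word $\sigma_0$ of polynomial length with the following properties. The recurrence*
$$\sigma_{i+1}=\Gamma(\sigma_i,\mu_{a(i)})\quad(i\in[H]),\qquad 
\mu_j=\begin{cases}\sigma_j&j<H,\\0&H\le j<M,\end{cases}$$
*defines words $\sigma_0,\dots,\sigma_H$. The word $\sigma_i$ contains $i$ and the address $a(i)\in[M]$ as fields. The addresses $a(0),\dots,a(H-1)$ are distinct, and each satisfies $a(i)\le i$ or $a(i)\ge H$. A designated bit of $\sigma_H$ is $1$ if and only if $\xi\in\Lambda$.*

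*Proof.* Let $w$ be the word length of the RAM deciding $\Lambda$. Represent its memory by a binary trie of depth $w$, in which missing subtrees represent zeros.

Each $\sigma_i$ has a field that can hold one trie node, consisting of two child pointers or one data word. A pointer to a node is the index of the word in which it was created. The word $\sigma_i$ also holds $\xi$, the registers and control state, the root pointer, and a buffer for $w+1$ nodes.

To access an address, read the existing nodes on its path into the buffer, one per step. Then create a fresh copy of the whole path, from leaf to root, one node per step, updating the data word if required. Pointers to subtrees off the path are kept. The nodes just read no longer belong to the trie, so they are never read again. A step with nothing to read uses $a(i)=H+i$.

First load $\xi$ into memory, then simulate the RAM, and then idle. Each instruction takes $O(w)$ steps, so a power of two $H=2^nn^{O(1)}$ suffices. Each step is a polynomial-time function of two words of polynomial length, which gives $\Gamma$. ∎

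### 4.2 Rules on words

A *word system* consists of finitely many arrays indexed by $[M]$, a list of facts and a list of rules. Each array entry is undefined or holds a word of a common length.

A *fact* assigns one word to all entries of an array in a given interval. A *rule* has the form
$$Y_1[\theta]=y_1,\quad Y_2[\theta+\delta]=y_2,\quad g(y_1,y_2)=1
\quad\Longrightarrow\quad Y_0[\theta+\delta']=h(y_1,y_2),$$
where the *guard* $g$ and the function $h$ are circuits. It applies to every $\theta$ for which the indices lie in $[M]$. A rule with one premise is obtained by repeating that premise. The system is *consistent* if no two different values can be derived for the same entry.

**Lemma 9.** *Given a consistent word system and a designated bit of an entry that it derives, one can construct in polynomial time a Horn shift formula of length $M$ that is satisfiable if and only if that bit is $1$.*

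*Proof.* For each array $Y$, take a name $Y^{\rm def}$ meaning "defined", and names $Y^{k,\beta}$ meaning "bit $k$ equals $\beta$". Write all circuits with NAND gates. For each wire $e$ of each rule, take names $e^0,e^1$.

Facts become families of unit clauses. A rule gives the following families, for all bit values, over its range of $\theta$.

* If $e$ is the input wire for bit $k$ of $y_1$, take
$$Y_1^{\rm def}(\theta)\wedge Y_2^{\rm def}(\theta+\delta)\wedge Y_1^{k,\beta}(\theta)\Rightarrow e^\beta(\theta).$$
Treat the bits of $y_2$ in the same way.
* If $e=\mathrm{NAND}(e_1,e_2)$, take $e_1^{\beta_1}(\theta)\wedge e_2^{\beta_2}(\theta)\Rightarrow e^{1-\beta_1\beta_2}(\theta)$.
* For the output wires $g$ and $h_k$, take $g^1(\theta)\Rightarrow Y_0^{\rm def}(\theta+\delta')$ and $g^1(\theta)\wedge h_k^\beta(\theta)\Rightarrow Y_0^{k,\beta}(\theta+\delta')$.

Consider the assignment that records exactly the derived entries, together with the wire values of those rule instances whose two input entries are derived. By consistency, it satisfies all these clauses. By induction on derivations, every variable it makes true is true in every satisfying assignment.

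Finally add the single clause $\neg Y^{k,0}(\theta)$ for the designated bit. ∎

### 4.3 Routing the reads

Call each $i\in[H]$ a *request*. It must travel from position $i$ to position $a(i)$ along a route that depends only on itself and earlier requests.

For $0\le k\le m$, let $a_k(i)$ be the number formed by the $k$ leading bits of the $m$-bit address $a(i)$. Define
$$\rho_k(i)=\bigl|\{i'<i:a_k(i')=a_k(i)\}\bigr|,\qquad P_k(i)=a_k(i)\,2^{m-k}+\rho_k(i).$$
The addresses are distinct, so $\rho_k(i)<2^{m-k}$. Hence $P_k$ is an injection into $[M]$. Moreover $P_0(i)=i$ and $P_m(i)=a(i)$.

For $k<m$, let $\beta_k(i)$ be the $(k+1)$st leading bit of $a(i)$. For $0\le j\le m$, obtain $P_{k,j}(i)$ from $P_k(i)$ by replacing its $j$ lowest bits with those of $P_{k+1}(i)$. Thus $P_{k,0}=P_k$, $P_{k,m}=P_{k+1}$, and
$$P_{k,j+1}(i)-P_{k,j}(i)\in\{0,2^j,-2^j\}.$$
The next lemma is the classical argument for packing in a butterfly network.

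**Lemma 10.** *For fixed $k$ and $j$, the map $i\mapsto(\beta_k(i),P_{k,j}(i))$ is injective.*

*Proof.* Suppose $i'<i$ have the same image. The $k$ leading bits of $P_{k,j}(i)$ form $a_k(i)$, so $a_{k+1}(i')=a_{k+1}(i)$. Counting the requests in $[i',i)$ that share this prefix of length $k+1$, or of length $k$, gives
$$0<P_{k+1}(i)-P_{k+1}(i')\le P_k(i)-P_k(i').$$
The last difference is less than $2^j$, because its two terms agree outside their $j$ lowest bits. The first difference is divisible by $2^j$, because its two terms agree in those bits. This is a contradiction. ∎

*Proof of Proposition 7.* We build a word system with arrays $S$ and $\mathrm{Mem}$, and with routing arrays $Q_k$, $C_k$ and $B_{k,\beta,j}$. Each routing array $Y$ has a twin $Y'$ for replies.

For $k=0,\dots,m-1$ in turn, request $i$ is to visit the entries
$$Q_k[P_k(i)],\qquad C_k[P_k(i)],\qquad B_{k,\beta_k(i),j}[P_{k,j}(i)]\quad(j=0,\dots,m).$$
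It ends at $Q_m[a(i)]$. Its message holds $\sigma_i$, the list of entries visited including the current one, and the counts described below. Words of polynomial length suffice.

The facts are $S[0]=\sigma_0$ and $\mathrm{Mem}[j]=0$ for $H\le j<M$. The rules are as follows.

1. *Start.* If $S[i]$ has index field $i<H$, copy it to $\mathrm{Mem}[i]$ and start a message at $Q_0[i]$.
2. *Count.* Move the message of request $i$ from $Q_k[p]$ to $C_k[p]$. For $\beta=0,1$, append the count
$$n_\beta=\bigl|\{i'\le i:a_k(i')=a_k(i),\ \beta_k(i')=\beta\}\bigr|.$$
If $p$ is divisible by $2^{m-k}$, then $\rho_k(i)=0$, and one rule computes the counts from $Q_k[p]$ alone. Otherwise a second rule also uses $C_k[p-1]$, which belongs to the preceding request with the same prefix. Since $\rho_{k+1}(i)=n_{\beta_k(i)}-1$, the message now determines $P_{k+1}(i)$.
3. *Move.* Pass the message from $C_k$ through $B_{k,\beta_k(i),0},\dots,B_{k,\beta_k(i),m}$ to $Q_{k+1}$. Each move has shift $0$ or $\pm2^j$. Use one rule for each possible move, with a guard that checks from the message that this move is the correct one.
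4. *Read.* Combine $Q_m[p]$ and $\mathrm{Mem}[p]$ into a reply at $Q_m'[p]$.
5. *Return.* Move the reply backwards along its recorded route in the twin arrays. Again use one guarded rule for each possible move.
6. *Step.* From the reply at $Q_0'[i]$, derive $S[i+1]=\Gamma(\sigma_i,\mu_{a(i)})$.

There are $O(m^2)$ arrays and rules, and all circuits have polynomial size.

By Lemma 10 and the injectivity of $P_k$, different requests never visit the same entry. So the intended contents give at most one word to each entry. They include the facts and are closed under the rules. Hence the system is consistent.

All intended entries are derived, by induction on $i$. Suppose $S[0],\dots,S[i]$ and all entries of earlier requests have been derived. Besides its own message, request $i$ needs only counts of earlier requests and $\mathrm{Mem}[a(i)]$. The latter is available because $a(i)\le i$ or $a(i)\ge H$. So the request returns and produces $S[i+1]$.

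Thus $S[H]=\sigma_H$ is derived. Apply Lemma 9 to its designated bit. ∎

## 5. Minimum-cost flow over time is PSPACE-hard

### 5.1 Transport systems

A *transport system* of length $N$ has finitely many *left tracks* and *right tracks*, each a copy of $[N]$. It also has two lists.

* A *block* consists of a track, a nonempty interval in $[N]$ and a positive integer *rate*. It places that much supply (on a left track) or demand (on a right track) at each point of the interval. Overlapping blocks add up.
* A *link* $(i,j,\delta)$, with $|\delta|\le N$, may carry any nonnegative amount from point $\theta$ of left track $i$ to point $\theta+\delta$ of right track $j$, whenever both points exist.

The system is *feasible* if all supplies and demands can be met exactly. Numbers are written in binary.

**Lemma 11.** *Feasibility of transport systems is PSPACE-hard, even when the numbers of tracks, blocks and links are fixed and total supply equals total demand.*

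*Proof.* We use deterministic counter machines. Their instructions are "increment counter $i$ and go to $q'$" and "if counter $i$ is zero go to $q'$, else decrement it and go to $q''$".

Minsky's simulation [20] stores the two halves of a Turing tape as integers. It simulates space $S$ with a constant number of counters bounded by $2^{O(S)}$. Apply it to a machine for a PSPACE-complete language, and clear the counters on acceptance. We obtain a fixed machine with $h$ counters and states $q_0\neq q_f$ for which the following problem is PSPACE-hard.

> Given $k$ and $W\ge2$ in binary, does the machine get from $(q_0;k,0,\dots,0)$ to $(q_f;0,\dots,0)$? It is promised that all counters stay below $W$.

*Step 1: a reachability problem.* Put $N=W^h$, and encode counter values $n_0,\dots,n_{h-1}$ as $\theta=\sum_in_iW^i$. Then $n_i=0$ if and only if $\theta\bmod W^{i+1}<W^i$.

Build a fixed digraph whose arcs carry shifts. It has a node for each state. An increment at $q$ gives an arc $q\to q'$ with shift $W^i$. A test at $q$ gives two new *test nodes* $v_0,v_1$ and paths $q\to v_0\to q'$ and $q\to v_1\to q''$. The arc $v_1\to q''$ has shift $-W^i$, and the other three have shift $0$.

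Each test node $v$ has a *forbidden set*
$$F_v=\{\theta\in[N]:\theta\bmod P\in J\},\qquad P=W^{i+1},$$
where $J=[W^i,P)$ for $v_0$ and $J=[0,W^i)$ for $v_1$. For states put $F_v=\emptyset$.

Let $U$ be the digraph on the pairs $(v,\theta)$ with $\theta\in[N]\setminus F_v$. An arc $v\to w$ with shift $\delta$ gives the arc $(v,\theta)\to(w,\theta+\delta)$ whenever both ends exist. The walks in $U$ from $(q_0,k)$ follow the run of the machine. So the machine accepts if and only if $(q_f,0)$ is reachable from $(q_0,k)$.

*Step 2: the main tracks.* For each node $v$, take a left track $v^L$ and a right track $v^R$, each with a block of rate $1$ on $[N]$. Add an *idle link* $(v^L,v^R,0)$. For each arc $v\to w$ with shift $\delta$, add the link $(v^L,w^R,\delta)$. Add one more unit of supply at point $k$ of $q_0^L$, and one more unit of demand at point $0$ of $q_f^R$.

*Step 3: removing the forbidden points.* A forbidden set can consist of exponentially many intervals. We remove it with a gadget of constant size.

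Fix a test node $v$ with its $P$ and $J$, and put $K=N/P$. Add private tracks $a^L,a^R$, each with a block of rate $K$ on $[N]$. Give $a^R$ a second block of rate $K$ on $J$. Add the links
$$(a^L,a^R,0),\qquad(a^L,a^R,-P),\qquad(v^L,a^R,0).$$

These links preserve residues modulo $P$. In the residue class of $\rho\in[P]$, the demand of $a^R$ exceeds the supply of $a^L$ by $K$ if $\rho\in J$, and by $0$ otherwise. This difference is exactly the amount taken from that class of $v^L$. The class has $K$ points, each with supply $1$. So the gadget must take all the supply of $v^L$ on $F_v$, and nothing elsewhere.

The gadget can do this. For $\rho\notin J$, use only its first link. For $\rho\in J$, let point $\rho$ of $a^L$ send $K$ along the first link. For $1\le j<K$, let point $\rho+jP$ send $j$ along the first link and $K-j$ along the second. Including the unit from $v^L$, point $\rho$ of $a^R$ receives $2K$, and the other points of its class receive $K$, as required.

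Also add the mirror image of the gadget, obtained by exchanging left with right and supply with demand, and negating shifts. It meets exactly the demand of $v^R$ on $F_v$. Total supply equals total demand.

*Step 4: correctness.* After the gadgets have acted, there remain one unit of supply and one unit of demand for each vertex of $U$, together with the two extra units.

Suppose these can be met. Identify the left and right copies of each vertex. The non-idle links then carry a flow of value $1$ in $U$ from $(q_0,k)$ to $(q_f,0)$, so a path exists.

Conversely, given a simple path, send one unit along each of its arcs. Send one unit along the idle link at each vertex of $U$ that is not an interior vertex of the path. This meets all remaining supplies and demands. ∎

### 5.2 From transport systems to four vertices

**Lemma 12.** *Feasibility of a transport system whose total supply equals its total demand reduces in polynomial time to minimum-cost flow over time, with or without storage. The graph is $s\rightrightarrows x\rightrightarrows y\rightrightarrows t$. It has one arc for each block and each link, and all costs are positive.*

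*Proof.* We first put all tracks on one time axis. Number the left tracks $0,\dots,p-1$ and the right tracks $1,\dots,q$. Put $B=2N$ and $T=(pq+1)B$.

Map point $\theta$ of left track $i$ to time $iB+\theta$, and point $\theta$ of right track $j$ to time $jpB+\theta$. Replace a link $(i,j,\delta)$ by the shift
$$\Delta=(jp-i)B+\delta,$$
which satisfies $0<\Delta<T$.

This creates no new connections. Suppose $\Delta$ leads from point $\theta$ of left track $i'$ to point $\theta'$ of right track $j'$. Then
$$\bigl((jp-i)-(j'p-i')\bigr)B=\theta'-\theta-\delta.$$
The right side has absolute value less than $B$, so both sides vanish. Hence $i'=i$, $j'=j$ and $\theta'=\theta+\delta$.

From now on, blocks are intervals of this time axis. Let $d$ be the total supply. The network has the following arcs.

| Object | Arc | Capacity | Transit time | Cost |
|---|---|---|---|---|
| supply block on $[\alpha,\beta]$ of rate $r$ | $s\to x$ | $r$ | $\alpha$ | $2T-2\beta-1$ |
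| link with shift $\Delta$ | $x\to y$ | $d$ | $\Delta$ | $2T-2\Delta$ |
| demand block on $[\alpha',\beta']$ of rate $r$ | $y\to t$ | $r$ | $T-1-\beta'$ | $2\alpha'-1$ |

All costs are positive, since $\beta<T$, $\Delta<T$ and $\alpha'\ge B$. We ask for a flow of value $d$ and cost at most
$$4Td-\sum_{\text{blocks}}r\ell^2,\tag{2}$$
where $r$ is the rate of a block and $\ell$ is its number of points.

Consider a path in $G^T$ that reaches $x$ at time $\theta$, leaves $y$ at time $\theta'$, and has waiting time $\omega$. In the notation of its three arcs, $\theta\ge\alpha$, $\theta'\le\beta'$ and $\Delta=\theta'-\theta-\omega$. Its cost is therefore
$$4T+\bigl(2(\theta-\beta)-1\bigr)+\bigl(2(\alpha'-\theta')-1\bigr)+2\omega.\tag{3}$$

Sum (3) over a path decomposition of a flow of value $d$. The first term contributes $4Td$.

For a given supply arc, the second term is negative when $\alpha\le\theta\le\beta$ and positive when $\theta>\beta$. The arc delivers at most $r$ units at each time. So its total contribution is at least
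$$-r\bigl(1+3+\dots+(2\ell-1)\bigr)=-r\ell^2.$$
Equality holds exactly when the arc delivers $r$ at each time in $[\alpha,\beta]$ and nothing at other times.

Symmetrically, each demand arc contributes at least $-r\ell^2$ through the third term. Equality holds exactly when it takes $r$ from $y$ at each time in $[\alpha',\beta']$ and nothing at other times. The last term is nonnegative, and its sum vanishes exactly when no flow waits.

Thus every flow of value $d$ costs at least (2). A flow attains (2) if and only if it is storage-free and realizes exactly the prescribed supplies at $x$ and demands at $y$. Such flows are precisely the solutions of the transport system, since no link ever needs to carry more than $d$. ∎

Lemmas 11 and 12 prove the hardness part of Theorem 3.

### 5.3 Variants

**Maximum and quickest flows.** Let $R$ be the sum of the rates of the supply blocks. Add a new source $s_0$ and two arcs of capacity $R$ and transit time $0$: an arc $s_0\to s$ of cost $0$, and an arc $s\to t$ of cost $4T$. The graph is still series-parallel.

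The maximum flow value is now $RT$, and no smaller horizon permits this value. By (3), a flow of value $RT$ and cost at most $4RT^2-\sum r\ell^2$ exists exactly when the transport system is feasible. In that case the arc $s\to t$ takes all flow not needed by the blocks. So finding the minimum cost among maximum flows, or among quickest flows, is PSPACE-hard in a fixed graph with five vertices.

**Three vertices.** Fleischer and Skutella [9] proved that allowing storage does not lower the minimum cost of a single-commodity flow over time. With storage allowed, we may delete loops, arcs into $s$ and arcs out of $t$. We may then forbid storage again.

With three vertices, every remaining path is a single arc or has the form $s\to x\to t$. Time at $x$ splits into $O(|A|)$ intervals on which the set of usable arcs is constant. Averaging makes the flow constant on each interval. This gives a linear program of polynomial size.

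**Hardness in Corollary 5.** Start from the network of Lemma 12 without costs, and delete the supply arcs. Let $D=\sum r(\beta'+1)$, summed over the demand blocks. Add a vertex $s'$ and an arc $s\to s'$ of transit time $0$, with capacity $D$ at time $0$ and capacity $0$ afterwards.

A *feeder* of rate $r$ for an interval $[\alpha,\beta]$ is a private chain of arc bundles that starts at $s'$ and has exactly the path transit times $\alpha,\dots,\beta$. It consists of a fixed delay $\alpha$, optional delays $1,2,4,\dots$, and an optional remainder, so it has $O(\log T)$ arcs. These arcs have capacity $D$. The chain ends with one further arc of capacity $r$ and transit time $0$. Without storage, a feeder can deliver only at times in $[\alpha,\beta]$, and at most $r$ at each.

For each supply block, add the corresponding feeder into $x$. For each demand block on $[\alpha',\beta']$, add a feeder of the same rate for $[0,\alpha'-1]$ into $y$.

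The feeders can deliver at most $d+\sum r\alpha'=D$ in total. The demand arcs can also accept at most $D$, since each can be entered only during $[0,\beta']$. A flow of value $D$ must therefore saturate all of them. What is left for the link arcs is exactly the transport system. Hence value $D$ is attainable if and only if that system is feasible. ∎

## 6. Minimum-cost flow over time is in PSPACE

We use two published results.

**(A) Isolation** (Fenner, Gurjar and Thierauf [8, Section 3]). For every $\nu$ there is a family of nonnegative integer edge weightings of $K_{\nu,\nu}$ with the following property. Every spanning subgraph that has a perfect matching has a unique minimum-weight perfect matching under some member of the family. Indices of members and individual weights have $O(\log^2\nu)$ bits. The weights are explicit and computable in space $\log^{O(1)}\nu$.

**(B) Determinants** (Berkowitz [1], Borodin [3], see also [4]). Integer determinants are computable in uniform NC. Hence each bit of a determinant is computable in space polylogarithmic in the bit length of the matrix.

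Take $G^T$, omitting the intermediate holdover arcs if storage is forbidden. Costs are nonnegative, so we may delete loops and replace infinite capacities by $d$. Replace every arc by parallel arcs of capacity $1$. Add $d$ unit *return arcs* of cost $0$ from $(t,T-1)$ to $(s,0)$.

Form a bipartite graph with a left and a right copy of each unit arc. Join the left copy of $e$ to the right copy of $e'$, at cost $c_e$, whenever the head of $e$ is the tail of $e'$. Also join the two copies of each non-return arc, at cost $0$.

Perfect matchings correspond to collections of arc-disjoint closed trails that cover all return arcs. By integrality of minimum-cost flows, the minimum cost of a perfect matching equals the optimum $\mathrm{OPT}$ of the flow problem. The bipartite graph has $\nu\le2^{L^{O(1)}}$ vertices on each side. Its edges and costs can be computed on demand in polynomial space.

We now use the determinant method of Mulmuley, Vazirani and Vazirani [21]. Choose an integer $Z\le 2^{L^{O(1)}}$ larger than $\nu$ times every weight in (A). For a member $w$ of the family, let $A_w$ be the $\nu\times\nu$ matrix with entry $2^{Zc(f)+w(f)}$ for each edge $f$, and $0$ elsewhere.

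If there is no perfect matching, every $\det A_w$ is zero. Otherwise every term of every $\det A_w$ is divisible by $2^{Z\cdot\mathrm{OPT}}$.

Consider the union of all minimum-cost perfect matchings. By complementary slackness, every perfect matching in this union has minimum cost. By (A), some $w$ isolates one of them. For this $w$, the determinant has a unique term of least exponent, and that exponent is below $Z(\mathrm{OPT}+1)$. Writing $v_2$ for the $2$-adic valuation, we obtain
$$\mathrm{OPT}=\min_{w:\ \det A_w\ne0}\left\lfloor\frac{v_2(\det A_w)}{Z}\right\rfloor .$$

Each $A_w$ has bit length at most $2^{L^{O(1)}}$, and any of its bits can be recomputed in polynomial space. By (B), the same is true of the bits of $\det A_w$. Enumerating $w$ and the bit positions evaluates the formula in polynomial space.

This completes the proof of Theorem 3. The argument needs only that the capacity and cost of each arc of $G^T$ have polynomial bit length and be computable in polynomial space. So it also gives the upper bound in Corollary 5. ∎
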